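# Configuration spaces and embeddings of polyhedra in codimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact polyhedron of dimension $k\le d-3$ embeds piecewise linearly in $\mathbb R^d$ if and only if its configurations of at most $m$ points can be mapped to configurations in $\mathbb R^d$, coherently with respect to forgetting and collision. Here $m$ is any positive integer with $m(d-k-2)\ge k-1$. The case $m=2$ is Weber's deleted product criterion. The proof builds the complement of the desired embedding by homology truncation and then realizes it by surgery.

**Contents.** 1. Introduction. 2. Spaces of Formal Embeddings. 3. Homology Truncation. 4. Preview of the Main Proof. 5. The Homotopy Step. 6. The Surgery Step. 7. The Extension Step. 8. The Main Proof. Appendix A: Cubes and Coverings. Appendix B: Poincaré Embeddings of Discs.

## 1. Introduction

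When does a compact $k$-dimensional polyhedron $K$ embed in $\mathbb R^d$? We start with an informal account of the problem.

Write $F(X,j)$ for the space of ordered $j$-tuples of distinct points of $X$. An embedding $f$ gives a $\Sigma_2$-equivariant map
$$F(K,2)\to S^{d-1},\qquad (x,y)\mapsto \frac{f(x)-f(y)}{|f(x)-f(y)|}.$$
Weber [We], extending work of van Kampen, Shapiro, Wu and Haefliger, proved that if $2d\ge 3k+3$ then the existence of an equivariant map implies the existence of a piecewise linear (PL) embedding. For $d\ge4$ this implication fails outside that range [SS], [FKT], [SSS].

The natural remedy is to use more points. For smooth manifolds in codimension at least three it succeeds, by the embedding calculus of Goodwillie, Klein and Weiss [GK2], [GW]; see [BW] for a formulation in terms of configurations. For polyhedra, Arone and Krushkal [AK] have constructed higher obstructions from configuration spaces. These are necessary conditions. To our knowledge no condition of this kind has been shown to be sufficient for general polyhedra outside Weber's range. The difficulty is local: near a vertex, embedding $K$ amounts to embedding the link, so there is no bundle theory to start from.

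We give a necessary and sufficient condition whenever $d-k\ge3$. It asks for a *formal embedding of order $m$*, a homotopy coherent rule that assigns disjoint or nested balls in $\mathbb R^d$ to disjoint or nested small pieces of $K$, with at most $m$ disjoint pieces at a time. Sufficiency is proved as follows.

- **Step One (extension).** Pass from order $m$ to all higher orders by obstruction theory.
- **Step Two (homotopy).** Construct spaces that could serve as the complement of $K$ and as its local complements along the faces.
- **Step Three (surgery).** Realize these spaces by an embedding, one face at a time.

Some remarks may help to place the argument.

First, Step Two rests on the central idea of Goodwillie and Klein's paper on Poincaré embeddings [GK1, §§3, 6]. To supply the missing initial corner of a cube of pushouts, they take the homotopy limit of the other corners and truncate its homology. They use this to compare spaces of embeddings. We use it to manufacture the complement of an embedding that is not yet known to exist.

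Second, several other ideas are borrowed. Tillmann and Weiss [TW], [T] recover the complement of a given embedding from complements of finite sets. Desuspension by a limit of wedges goes back to Hopkins; see [KSV]. Step One follows the pattern of the tower for maps of operads in [GöW]. Step Three iterates the Browder–Casson–Haefliger–Sullivan–Wall theorem, in the spirit of stratified surgery [Wei].

Third, nested pieces record collisions of points, which the obstructions of [AK] do not. Some such record is needed. There are polyhedra that map to $\mathbb R^d$ with arbitrarily small point inverses but do not embed [SS], and such maps already act on configurations of well separated points.

Here are the definitions in more detail. We take $K$ to be a nonempty union of faces of a cube $[0,1]^N$. This loses nothing: a simplicial complex with $N$ vertices is PL homeomorphic to the set of $x\in[0,1]^N$ whose support is a simplex and whose largest coordinate is $1$.

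A *box* is a product of $N$ closed intervals of positive length, each a proper subset of $[0,1]$. A *nest* is a finite set $\Lambda$ of boxes meeting $K$, any two of which are disjoint or comparable under inclusion. Its *width* is the largest number of pairwise disjoint members. Let $\operatorname{Conf}(\Lambda)$ be the space of families $(D_Q)_{Q\in\Lambda}$ of closed round balls in $\mathbb R^d$ such that
$$Q\cap Q'=\emptyset\ \Rightarrow\ D_Q\cap D_{Q'}=\emptyset,\qquad Q\subsetneq Q'\ \Rightarrow\ D_Q\subset\operatorname{int}D_{Q'}.$$
Forgetting balls makes this a contravariant functor on the poset $\mathcal L_m$ of nests of width at most $m$. A *formal embedding of order $m$* is a point of
$$\operatorname{FE}_m(K,\mathbb R^d)=\operatorname*{holim}_{\Lambda\in\mathcal L_m^{op}}\operatorname{Conf}(\Lambda).$$
In order two this is the space of equivariant maps $F(K,2)\to S^{d-1}$, up to weak equivalence (Remark 7.5).

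**Theorem A.** *Let $\dim K=k\le d-3$, and let $m\ge1$ satisfy $m(d-k-2)\ge k-1$. Then $K$ embeds piecewise linearly in $\mathbb R^d$ if and only if it has a formal embedding of order $m$.*

For $m=1$ the inequality is the general position bound $d\ge2k+1$. For $m=2$ it is Weber's bound, and for $m=3$ it is $3d\ge4k+5$. It agrees for all $m$ with the bound that [GW] gives for smooth manifolds. We treat existence only, and make no claim about the homotopy type of the space of embeddings or about codimension two.

The proof passes through a second criterion. Let $P$ be the poset of faces of $K$, including the empty face $\varnothing$. Write $|\tau|$ for dimension, with $|\varnothing|=-1$. Let $A_K(\tau)$ be the part of the augmented cellular cochain complex spanned by the faces $\sigma\ge\tau$, regraded so that $\sigma$ has homological degree $d-1-|\sigma|$. If $K$ lay in $S^d$, Alexander duality would identify this with the reduced chains of the complement of $K$ near an interior point of $\tau$, or of $S^d-K$ when $\tau=\varnothing$.

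A *complement diagram* for $K$ is a functor $Y$ from $P^{op}$ to simply connected spaces, together with an equivalence of diagrams $\tilde C_*Y\simeq A_K$.

**Theorem B.** *If $k\le d-3$, then $K$ embeds piecewise linearly in $\mathbb R^d$ if and only if it has a complement diagram.*

Just outside Weber's range, one secondary class suffices. The pair $(W_3,W_3')$ below is defined in Section 7.

**Corollary C.** *Let $k=2\ell$ and $d=3\ell+1$, with $\ell\ge2$. Each equivariant map $\phi:F(K,2)\to S^{d-1}$ determines a class $o(\phi)\in H^{3k}(W_3,W_3')$ with twisted integer coefficients. The polyhedron $K$ embeds in $\mathbb R^d$ if and only if $o(\phi)=0$ for some $\phi$.*

A word about conventions. Diagrams are homotopy coherent unless they are called strict, and every diagram over a poset is equivalent to a strict one. Chain complexes are integral, and $\tilde C_*X$ is the fiber of $C_*X\to\mathbb Z$. We write $\mathcal P_0(T)$ for the poset of nonempty subsets of a finite set $T$.

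Section 2 proves that embeddings give formal embeddings. Section 3 develops truncation for diagrams, and Section 4 illustrates its use. Sections 5, 6 and 7 carry out Steps Two, Three and One, and Section 8 assembles them. The appendices state the results we quote and adapt one of them to low dimensions.

## 2. Spaces of Formal Embeddings

The *type* of a box $Q=\prod Q_v$ is the face of the cube whose $v$th factor is $\{0\}$ if $0\in Q_v$, is $\{1\}$ if $1\in Q_v$, and is $[0,1]$ otherwise. The faces that meet $Q$ are exactly those containing its type. So $Q$ meets $K$ if and only if its type $\tau$ is a face of $K$. In that case $Q\cap K$ is a cone with apex the center of $Q\cap\tau$, and $\operatorname{int}Q\cap K$ is star-shaped about that point. Interiors of boxes are taken relative to the cube.

Adjoin to a nest $\Lambda$ a largest element $\infty$. The *children* of $Q\in\Lambda\cup\{\infty\}$ are the maximal members properly contained in $Q$.

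**Lemma 2.1.** *Taking centers gives a weak equivalence*
$$\operatorname{Conf}(\Lambda)\to\prod_{Q\in\Lambda\cup\{\infty\}}F(\mathbb R^d,\operatorname{children}(Q)).$$

*Proof.* Rescaling each $D_Q$ to the unit ball identifies $\operatorname{Conf}(\Lambda)$ with a product of spaces of disjoint little balls. The map is homotopic to the product of the usual equivalences. ∎

**Proposition 2.2.** *If $K$ has a PL embedding $f$ in $\mathbb R^d$, then it has formal embeddings of all orders.*

*Proof.* A *framed disc* is a smooth embedding $e:D^d\to\mathbb R^d$ with a path in $GL_d(\mathbb R)$ from the identity to $de(0)$. Define $\operatorname{Conf}^+(\Lambda)$ using framed discs $e_Q$ in place of round balls. The natural map $\operatorname{Conf}(\Lambda)\to\operatorname{Conf}^+(\Lambda)$ is a weak equivalence. Indeed, choosing the discs one generation at a time, from the outside in, expresses both sides as towers of fibrations, and corresponding fibers are equivalent to the same products of configuration spaces.

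Let $Z(\Lambda)\subset\operatorname{Conf}^+(\Lambda)$ be the subfunctor on which $f(Q\cap K)\subset e_Q(\operatorname{int}D^d)$ for all $Q$. It suffices to show that each $Z(\Lambda)$ is weakly contractible, for then $\operatorname{holim}Z$ is nonempty.

Take a compact subset of $Z(\Lambda)$. Each $f(Q\cap K)$ is collapsible, so it has arbitrarily small neighborhoods that are smooth discs [H]. Choose such discs $\Delta_Q$, disjoint or nested as $\Lambda$ prescribes, and so small that $\Delta_Q\subset e_Q(\operatorname{int}D^d)$ throughout the compact subset. We show that the subspace of $Z(\Lambda)$ defined by these inclusions is contractible.

It is again a tower of fibrations. Each fiber is a product of spaces of the following kind: disjoint framed discs $e_i$ in an open set, containing given disjoint discs $\Delta_i$ in their interiors. Ignoring the framing paths, the maps $e_i^{-1}|\Delta_i$ fiber such a space over $\prod\operatorname{Emb}(\Delta_i,\operatorname{int}D^d)\simeq\prod GL_d(\mathbb R)$. The fiber is a space of exterior collars and is contractible. The framing paths cancel the factors $GL_d(\mathbb R)$. ∎

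## 3. Homology Truncation

We need the simply connected case of the existence statement in the truncation theorem.

**Theorem 3.1** ([K], [GK1, §3]). *Let $A\to D$ be a map with $D$ simply connected, and let $\ell\ge3$. Let $L_*$ be a nonnegatively graded complex of free abelian groups whose cohomology, with any coefficients, vanishes above degree $\ell$. If $C_*(D,A)\to L_*$ is $\ell$-connected, then there is a factorization $A\to X\to D$, with $X$ simply connected, such that $C_*(X,A)\to L_*$ is an equivalence.*

It extends to diagrams.

**Lemma 3.2.** *Let $\mathcal I$ be a finite poset whose chains have at most $h+1$ elements. Let $Z$ be an $\mathcal I$-diagram of simply connected spaces, and let $M^+$ be an $\mathcal I$-diagram of complexes with homology in degrees $0,\dots,d$. Suppose that $C_*Z\to M^+$ is objectwise $(d+h+1)$-connected. Then there is a map $Z'\to Z$ from a diagram of simply connected spaces such that $C_*Z'\to M^+$ is an equivalence.*

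*Proof.* Suppose that $Z'$ has been constructed below $i$, and put $A=\operatorname{hocolim}_{i'<i}Z'(i')$. Extending $Z'\to Z$ over $i$ amounts to factoring $A\to Z(i)$.

Let $L_*$ be the cofiber of $C_*A\to M^+(i)$. Since $C_*A\simeq\operatorname{hocolim}_{i'<i}M^+(i')$, the homology of $L_*$ lies in degrees $0,\dots,d+h$. Its cohomology therefore vanishes above $d+h+1$. The map $C_*(Z(i),A)\to L_*$ is $(d+h+1)$-connected, so Theorem 3.1 supplies $Z'(i)$. By the five lemma, $C_*Z'(i)\to M^+(i)$ is an equivalence. ∎

The input to truncation comes from the following estimate, which occurs in [GK1, §6].

**Lemma 3.3.** *Let $|T|=r\ge2$. Let $X$ be a $\mathcal P_0(T)$-diagram of simply connected spaces whose edges are $2$-connected and whose square faces are homotopy pushouts. Then $\operatorname{holim}X$ is simply connected, and $C_*(\operatorname{holim}X)\to\operatorname{holim}C_*X$ is $(r+2)$-connected.*

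*Proof.* By A.1, every $u$-dimensional face of $X$ is $(u+1)$-cartesian. For $t\in T$, the restriction map from $\operatorname{holim}X$ to the homotopy limit over $\mathcal P_0(T-t)$ is a base change of
$$X(\{t\})\to\operatorname*{holim}_{\emptyset\ne I\subset T-t}X(I\cup t),$$
which is $r$-connected. By induction, $\operatorname{holim}X$ maps to one of the spaces $X(\{t\})$ by a $2$-connected map. So it is simply connected.

Complete $X$ to a cartesian cube. In A.2 we may take $\kappa_U=|U|+1$ for $U\ne T$, and $\kappa_T=\infty$. The minimum over partitions is $r+2$, so the cube is $(2r+1)$-cocartesian. The total cofiber of its chain complexes has no homology below degree $2r+2$. The total fiber, being the $r$-fold desuspension of the total cofiber, has none below degree $r+2$. ∎

## 4. Preview of the Main Proof

Let $K=[0,1]$, and fix a large finite set $T\subset(0,1)$. Cutting $K$ at a nonempty subset $I\subset T$ leaves $|I|+1$ intervals. A formal embedding turns these into disjoint balls, whose complement in $S^d$ is a wedge of $|I|$ spheres of dimension $d-1$. As $I$ varies we obtain a cube of pushouts with its initial corner missing. That corner should be the complement of the arc.

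To find the local complement along the edge, use one more ball, the one assigned to an interval spanning $I$, and remove from it the balls of the $|I|-1$ middle intervals. This gives a wedge of $|I|-1$ spheres. The missing corner is now a desuspension, and Lemmas 3.3 and 3.2 produce the linking sphere $S^{d-2}$.

In general we cut in all $N$ directions and fill in missing corners one direction at a time. No face of $K$ extends in more than $k$ directions, so no sphere is desuspended more than $k$ times. The hypothesis $d-k\ge3$ is what keeps the edges of the cubes $2$-connected.

The result is a complement diagram. Removing a maximal face from $K$ attaches one cell to each affected complement. Read backwards, that is a Poincaré embedding of a disc, which surgery can realize.

## 5. The Homotopy Step

**Proposition 5.1.** *If $k\le d-3$ and $K$ has formal embeddings of all orders, then it has a complement diagram.*

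For $1\le v\le N$ choose a set $T_v\subset(0,1)$ with $r_v=2^{N-v+1}d$ elements. Note that
$$r_u=2d+\sum_{v>u}r_v.\tag{1}$$
Choose $\epsilon>0$ so that the points of each $T_v\cup\{0,1\}$ are more than $4\epsilon$ apart.

Consider pairs $(\tau,I)$, where $\tau\in P$ and $I=(I_1,\dots,I_N)$ with $I_v\subset T_v$. Order them by reverse inclusion in $\tau$ and inclusion in $I$. For $0\le u\le N$, let $\mathcal I_u$ be the subposet in which $I_v$ is empty exactly when $v\le u$. Thus
$$\mathcal I_u=P^{op}\times\prod_{v>u}\mathcal P_0(T_v).$$

Let $i=(\tau,I)\in\mathcal I_0$. Deleting the open $2\epsilon$-neighborhood of $I_v$ from $[0,1]$ leaves a left interval, a right interval and $|I_v|-1$ middle intervals. A *tile* of $I$ is a product of such intervals. A *hole* of $i$ is a tile whose type is a face of $K$ containing $\tau$.

If $\tau\ne\varnothing$, the *frame* $R(i)$ is the box whose $v$th factor is $[\min I_v-\epsilon,\ \max I_v+\epsilon]$, extended to $0$ or to $1$ if the $v$th factor of $\tau$ is $\{0\}$ or $\{1\}$. It has type $\tau$. It properly contains the tiles whose type contains $\tau$, and it misses the other tiles.

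If $i\le i'$, then $R(i)\subset R(i')$ when both are defined. Also, every hole of $i'$ lies in a tile of $I$ that meets $K$. Hence
$$\text{every hole of }i'\text{ lies in a hole of }i\text{ or misses }R(i).\tag{2}$$
In particular, the frames and holes of the elements of a chain $c\subset\mathcal I_0$ form a nest $\Lambda(c)$.

**The linear model.** For any $I_v\subset T_v$, let $G(I_v)$ be the cochain complex with generators $e_0$, $e_1$ and $e_t$ $(t\in I_v)$ in degree $0$, a generator $e_*$ in degree $1$, and differential
$$\delta e_0=-e_*,\qquad \delta e_1=\delta e_t=e_*.$$
Give $e_0$ and $e_1$ the types $\{0\}$ and $\{1\}$, and give the other generators the type $[0,1]$. Each basis element of $\bigotimes_vG(I_v)$ then has a type, which is a face of the cube. The differential preserves or enlarges types.

Let $M(\tau,I)$ be the subquotient spanned by the basis elements whose type is a face of $K$ containing $\tau$. When $\tau=\varnothing$, add a generator in degree $-1$ with coboundary the class of $\bigotimes_v(e_0+e_1)$. Finally, place cochain degree $p$ in homological degree $d-1-p$. Inclusions make $M$ a strict functor of $(\tau,I)$.

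**Lemma 5.2.**

(a) *$M$ is concentrated in degrees $2,\dots,d$, and its restriction to $\mathcal I_N$ is $A_K$.*

(b) *Fix all variables except $I_u$. In the resulting cube, square faces are homotopy pushouts, and the cofibers of the edges are concentrated in degrees at least $3$.*

(c) *On $\mathcal I_0$ the homology of $M$ lies in degree $d-1$. It is the group of integer-valued functions on the holes, taken modulo constants if $\tau=\varnothing$. For $i\le i'$, the characteristic function of a hole $H$ of $i$ maps to that of the set of holes of $i'$ contained in $H$.*

*Proof.* The cochain degree of a basis element is its number of factors $e_*$, which is at most $k$. Also, $G(\emptyset)$ is the cellular cochain complex of $[0,1]$. This proves (a).

Adjoining $t$ to $I_u$ gives an injection. Its cokernel is spanned by the basis elements with $e_t$ in position $u$, and is independent of $I_u$. These elements have at most $k-1$ factors $e_*$, so their homological degree is at least $d-k\ge3$. This proves (b).

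Suppose $I_v\neq\emptyset$. Identify a cocycle $ae_0+be_1+\sum n_te_t$ with the function that is $a$ on the left interval, drops by $n_t$ on crossing $t$, and is $b$ on the right interval. This is compatible with enlarging $I_v$. Tensor products of such cocycles are functions on the tiles.

Now filter by the dimension of the type. The summand of type $\sigma$ in the associated graded complex is a tensor product of copies of $\mathbb Z$ and of complexes $\mathbb Z^{I_v}\to\mathbb Z$. Its cohomology lies in degree $0$. The characteristic function of a tile of type $\sigma$ involves only types containing $\sigma$, and the leading terms of these functions form a basis of that cohomology. So the holes give a basis for the cohomology of the subquotient. The extra generator for $\tau=\varnothing$ kills the constant function, which is nonzero because $K$ has a vertex. This proves (c). ∎

**Lemma 5.3.** *There is an $\mathcal I_0$-diagram $X_0$ of simply connected spaces with $\tilde C_*X_0\simeq M|\mathcal I_0$.*

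*Proof.* Take a formal embedding of order $n$, where $n$ bounds the widths of the finitely many nests $\Lambda(c)$. Let $\Pi(\Lambda)$ be the realization of the poset of nests in $\mathcal L_n$ containing $\Lambda$. It is contractible. By the Bousfield–Kan formula, the formal embedding is a strictly natural family of maps $\Pi(\Lambda)\to\operatorname{Conf}(\Lambda)$.

Let $c$ be a nonempty chain, $z\in\Pi(\Lambda(c))$ and $i\in c$. Using the balls determined by $z$, put
$$X_i(z)=D_{R(i)}-\bigcup_{H\text{ a hole of }i}\operatorname{int}D_H,$$
with $S^d$ in place of $D_{R(i)}$ if the face is empty. By (2), $X_i(z)\subset X_{i'}(z)$ for $i\le i'$ in $c$.

Let $\hat X(c)$ be the bundle over $\Pi(\Lambda(c))$ with fiber $X_{\min c}(z)$. If $c\subset c'$ then $\hat X(c')\subset\hat X(c)$, and this is a weak equivalence when $\min c=\min c'$. Define
$$X_0(i)=\operatorname*{hocolim}_{c\,\subset\,\{i'\le i\}}\hat X(c),$$
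with chains ordered by reverse inclusion. This is a strict functor of $i$.

The maps $\hat X(c\cup\{i\})\to\hat X(c)$ are weak equivalences. The functor $c\mapsto c\cup\{i\}$ is right adjoint to the inclusion of the chains containing $i$, so it is cofinal. Among those chains $\{i\}$ is terminal. Hence $\hat X(\{i\})\to X_0(i)$ is a weak equivalence. Under these equivalences, $X_0(i)\to X_0(i')$ corresponds to an inclusion $X_i(z)\subset X_{i'}(z)$.

Thus $X_0(i)$ is simply connected, and its reduced homology lies in degree $d-1$. That group is generated by the spheres $\partial D_H$, freely except that their sum vanishes when the face is empty. The class of $\partial D_H$ maps to $\sum_{H'\subset H}[\partial D_{H'}]$. This is the diagram of groups in Lemma 5.2(c). Two diagrams of complexes with isomorphic homology diagrams, concentrated in one degree, are equivalent. ∎

*Proof of Proposition 5.1.* We construct $\mathcal I_u$-diagrams $X_u$ of simply connected spaces with $\tilde C_*X_u\simeq M|\mathcal I_u$, starting from $X_0$. By Lemma 5.2(a), $X_N$ will be a complement diagram.

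Suppose $X_{u-1}$ is given, and write $\mathcal I_{u-1}=\mathcal I_u\times\mathcal P_0(T_u)$. By Lemma 5.2(b), simple connectivity and the Whitehead theorem, its restriction to each copy of $\mathcal P_0(T_u)$ satisfies the hypotheses of Lemma 3.3. Define $\mathcal I_u$-diagrams
$$Z=\operatorname*{holim}_{\mathcal P_0(T_u)}X_{u-1},\qquad M^+=\operatorname*{holim}_{\mathcal P_0(T_u)}C_*X_{u-1}.$$
Then $Z$ has simply connected values, and $C_*Z\to M^+$ is $(r_u+2)$-connected.

A cube of complexes of dimension at least two, with all square faces pushouts, is cartesian. So Lemma 5.2(b) identifies the fiber of the augmentation $M^+\to\mathbb Z$ with $M|\mathcal I_u$. In particular $M^+$ has homology in degrees $0,\dots,d$.

Chains in $\mathcal I_u$ have at most $h+1$ elements, where $h=k+1+\sum_{v>u}r_v$. By (1), $r_u\ge d+h$. Lemma 3.2 now gives $X_u\to Z$ with $C_*X_u\simeq M^+$, compatibly with augmentations. Hence $\tilde C_*X_u\simeq M|\mathcal I_u$. ∎

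## 6. The Surgery Step

In this section $K$ may be empty. A *dissection of $S^d$ of type $K$* consists of compact PL manifolds $E(\tau)\subset S^d$ of dimension $d-1-|\tau|$, for $\tau\in P$, and PL balls $B(\tau)\subset S^d$ of dimension $d-|\tau|$, for $\tau\ne\varnothing$. Their interiors are required to partition $S^d$, and their boundaries to satisfy
$$\partial E(\tau)=\bigcup_{\rho>\tau}E(\rho),\qquad \partial B(\tau)=E(\tau)\cup\bigcup_{\rho>\tau}B(\rho).$$
The $E(\tau)$ form a strict $P^{op}$-diagram. The boundary $\partial E(\tau)$ is both the colimit and the homotopy colimit of the $E(\rho)$ with $\rho>\tau$.

**Lemma 6.1.** *If $k<d$ and $S^d$ has a dissection of type $K$, then $K$ embeds piecewise linearly in $\mathbb R^d$.*

*Proof.* In the barycentric subdivision of $K$, the dual cone $D(\tau)$ is the cone on $\bigcup_{\rho>\tau}D(\rho)$. By downward induction this union is embedded in $\partial B(\tau)$. Identify $B(\tau)$ with the cone on its boundary and extend conically. The part of $D(\tau)$ off its base lands in $\operatorname{int}B(\tau)$, and these interiors are disjoint. The resulting embedding misses a point of $S^d$. ∎

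**Proposition 6.2.** *Let $k\le d-3$, and let $Y$ be a strict complement diagram for $K$. Then there are a dissection of type $K$ and a strictly natural weak equivalence $E\to Y$.*

*Proof.* We induct on the number of faces. If $K$ is empty, then $Y(\varnothing)$ is a simply connected homology $d$-sphere, and we take $E(\varnothing)=S^d$.

Otherwise let $\sigma$ be a maximal face, let $L$ be $K$ with the interior of $\sigma$ removed, and put $c=d-|\sigma|\ge3$. The space $Y(\sigma)$ is a simply connected homology $(c-1)$-sphere. Since no arrow of $P^{op}$ enters $\sigma$, we may replace it by $S^{c-1}$. For faces $\tau$ of $L$, put
$$Y^+(\tau)=\begin{cases}Y(\tau)\cup_{S^{c-1}}D^c&\text{if }\tau<\sigma,\\ Y(\tau)&\text{otherwise.}\end{cases}$$
On reduced chains this divides $A_K$ by the generator $\sigma$. So $Y^+$ is a complement diagram for $L$. By induction there are a dissection $(E,B)$ of type $L$ and a natural weak equivalence $g:E\to Y^+$.

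*Splitting.* For each $\tau<\sigma$, in order of decreasing dimension, we find a properly embedded disc $\Delta(\tau)\subset E(\tau)$ of dimension $|\sigma|-|\tau|-1$, with a regular neighborhood $\beta(\tau)$, such that
$$\partial\Delta(\tau)=\bigcup_{\tau<\rho<\sigma}\Delta(\rho),\qquad \beta(\tau)\cap\partial E(\tau)=\bigcup_{\tau<\rho<\sigma}\beta(\rho).\tag{3}$$
We also deform $g$ so that it is split along $\beta(\tau)$, in the sense of Appendix B, and restricts to a weak equivalence $\overline{E(\tau)-\beta(\tau)}\to Y(\tau)$.

Suppose this has been done for all $\rho$ with $\tau<\rho<\sigma$. The first union in (3) is a PL cell complex whose face poset is opposite to the open interval $(\tau,\sigma)$ in the face lattice of a cube. It is therefore a PL sphere of dimension $|\sigma|-|\tau|-2$. The second union is a block bundle $U$ over this sphere. The pieces $E(\rho)$ with $\rho\not<\sigma$ miss $U$ and map into $Y(\tau)$. So $g|\partial E(\tau)$ is split along $U$.

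Lemma B.2 now supplies $\Delta(\tau)$, $\beta(\tau)$ and a homotopy of $g|E(\tau)$ fixed on $\partial E(\tau)$. By homotopy extension, this deformation extends naturally to the $E(\tau')$ with $\tau'<\tau$.

When $|\tau|=|\sigma|-1$ we must check the degree hypothesis of that lemma. Put $n=\dim E(\tau)=d-1-|\tau|$. Let $O$ be the order complex of the faces $\rho>\tau$ of $L$. For such $\rho$ we have $Y^+(\rho)=Y(\rho)$, so there is a cofiber sequence
$$\operatorname{cofib}\Big(\operatorname*{hocolim}_{\rho}A_K(\rho)\to A_K(\tau)\Big)\to C_*(Y(\tau),\partial E(\tau))\to C_*(\mathrm{pt},O).$$
In each degree $A_L$ is a sum of representable diagrams, so the homotopy colimit is the span of these faces $\rho$. The first term is therefore spanned by $\tau$ and $\sigma$. It is acyclic, because their incidence number is $\pm1$.

The third term has no homology above degree $k-|\tau|\le n-2$. Thus $H_i(Y(\tau),\partial E(\tau))=0$ for $i\ge n-1$. The exact sequence of a triple shows that
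$$H_n(E(\tau),\partial E(\tau))\to H_n(Y^+(\tau),Y(\tau))$$
is an isomorphism, as required.

*The new dissection.* The discs $\Delta(\tau)$ give a cell structure on the ball $\Delta=\Delta(\varnothing)$, and the $\beta(\tau)$ form a block bundle over it. A block bundle over a ball is trivial [RS], so we may write $\beta(\tau)=\Delta(\tau)\times D^c$ compatibly for all $\tau<\sigma$.

Regard $\Delta$ as the cone on $\partial\Delta$ with apex $o$. Put $\Delta^+(\tau)=o*\Delta(\tau)$ for $\varnothing<\tau<\sigma$, and $\Delta^+(\sigma)=o$. For $\varnothing<\tau<\sigma$ define
$$B'(\tau)=B(\tau)\cup(\Delta^+(\tau)\times D^c),\qquad E'(\tau)=\overline{E(\tau)-\beta(\tau)}\cup(\Delta^+(\tau)\times S^{c-1}).$$
Also put
$$B'(\sigma)=o\times D^c,\qquad E'(\sigma)=o\times S^{c-1},\qquad E'(\varnothing)=\overline{E(\varnothing)-\beta(\varnothing)}.$$
Leave all other pieces unchanged.

For $\varnothing<\tau<\sigma$, the set $B'(\tau)$ is a union of two balls along the common face $\beta(\tau)$, so it is a ball. Likewise $E'(\tau)$ is a union of two manifolds along the common face $\Delta(\tau)\times S^{c-1}$. The boundary formulas follow from those for $(E,B)$ and from
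$$\partial\Delta^+(\tau)=\Delta(\tau)\cup\bigcup_{\tau<\rho\le\sigma}\Delta^+(\rho).$$
The open cells $\operatorname{int}\Delta^+(\rho)$ partition $\operatorname{int}\Delta$, so the interiors of the new pieces partition $S^d$. Hence $(E',B')$ is a dissection of type $K$.

The splitting of $g$ includes a map $\Delta\times S^{c-1}\to S^{c-1}=Y(\sigma)$. Use its restriction on each $\Delta^+(\tau)\times S^{c-1}$, and use $g$ elsewhere. This defines a natural map $E'\to Y$. It is a weak equivalence at $\sigma$ and at $\varnothing$ by construction. It is one at $\varnothing<\tau<\sigma$ because $E'(\tau)$ deformation retracts to $\overline{E(\tau)-\beta(\tau)}$. At the remaining faces nothing has changed. ∎

## 7. The Extension Step

Fix $j\ge2$ and a formal embedding $\phi$ of order $j-1$. We study its extensions to order $j$.

A nest of width $j$ has exactly $j$ minimal members, its *leaves*. The *cluster* of a member is the set of leaves it contains. Let $\Theta(\Lambda)$ be the set of clusters $J$ with $2\le|J|<j$, and call $\Lambda$ *simple* if $\Theta(\Lambda)$ is empty. An inclusion $\Lambda\subset\Lambda'$ of nests of width $j$ determines a bijection of leaves, under which $\Theta(\Lambda)\subset\Theta(\Lambda')$.

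Let $W_j$ be the realization of the poset of nests of width exactly $j$. Let $W_j'\subset W_j$ be that of the nonsimple nests.

**Lemma 7.1.** *The fiber of $\operatorname{FE}_j\to\operatorname{FE}_{j-1}$ over $\phi$ is equivalent to the space of sections of a fibration over $W_j$ that extend a given section over $W_j'$. The fibers of this fibration are total fibers of the cube $I\mapsto F(\mathbb R^d,\{1,\dots,j\}-I)$. In particular they are $(j-1)(d-2)$-connected.*

*Proof.* By right Kan extension, the fiber is $\operatorname{holim}_{\Lambda\in\mathcal L_j^{op}}\Phi(\Lambda)$, where $\Phi(\Lambda)$ is the homotopy fiber, over the point given by $\phi$, of
$$\operatorname{Conf}(\Lambda)\to\operatorname*{holim}_{\Lambda'\subset\Lambda,\ \Lambda'\in\mathcal L_{j-1}}\operatorname{Conf}(\Lambda').$$
If $\Lambda$ has width less than $j$, then $\Phi(\Lambda)$ is contractible. Such nests form a downward closed set, so they may be omitted from the limit.

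Let $\Lambda$ have width $j$. For a set $I$ of leaves, obtain $\Lambda_I$ by deleting every member whose cluster is $\{i\}$ for some $i\in I$. A subnest has smaller width exactly when it lies in some $\Lambda_{\{i\}}$. So $\Phi(\Lambda)$ is a total fiber of the cube $I\mapsto\operatorname{Conf}(\Lambda_I)$.

By Lemma 2.1 this cube is equivalent to a product of cubes, one for $\infty$ and one for each member with at least two leaves. The factor belonging to $Q$ is constant in direction $i$ unless $Q$ has a child with cluster $\{i\}$. If $\Lambda$ is not simple, every factor is constant in some direction, so $\Phi(\Lambda)$ is contractible. If $\Lambda$ is simple, one factor is the cube in the statement and the others are contractible. Moreover, an inclusion of simple nests induces an equivalence of cubes.

Let $\Lambda^s$ be the simple nest obtained by deleting the members whose cluster lies in $\Theta(\Lambda)$. The functor $\Psi(\Lambda)=\Phi(\Lambda^s)$ inverts all arrows, so it defines a fibration over $W_j$. The natural map $\Phi\to\Psi$ is an equivalence on simple nests.

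Let $R$ denote restriction to the nonsimple nests followed by right Kan extension. A simple nest has no nonsimple subnest, so checking objectwise gives $\Phi\simeq\Psi\times_{R\Psi}R\Phi$. Also $\operatorname{holim}R\Phi$ is contractible. Taking homotopy limits gives the description by sections. The connectivity is A.3. ∎

To estimate the dimension of $(W_j,W_j')$, label the leaves by $1,\dots,j$. Let $\Theta$ be a family of subsets $J\subset\{1,\dots,j\}$ with $2\le|J|<j$, any two disjoint or nested. Let $\bar\Theta$ be $\Theta$ together with the singletons. Let $\mathcal W_\Theta$ be the poset of labeled nests of width $j$ with $\Theta(\Lambda)\supset\Theta$.

For $x\in F(K,j)$, let $h_J(x)$ be the smallest product of closed intervals containing the points $x_i$, $i\in J$. Define an open semialgebraic subset $U_\Theta\subset F(K,j)$ by two conditions on the members of $\bar\Theta$:

- $h_J(x)$ and $h_{J'}(x)$ are disjoint whenever $J$ and $J'$ are disjoint;
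- no $h_J(x)$ has a factor equal to $[0,1]$.

Note that $U_\emptyset=F(K,j)$.

**Lemma 7.2.** *There are weak equivalences $|\mathcal W_\Theta|\simeq U_\Theta$, natural in $\Theta$ and under relabeling.*

*Proof.* Let $O(\Lambda)$ be the set of $x$ such that $x_i$ lies in the interior of the $i$th leaf. This is a contractible open subset of $U_\Theta$, and it shrinks as $\Lambda$ grows. By A.4 it suffices to show, for each $x\in U_\Theta$, that the poset of those $\Lambda\in\mathcal W_\Theta$ with $x\in O(\Lambda)$ is weakly contractible.

Small box neighborhoods $b_J$ of the sets $h_J(x)$, for $J\in\bar\Theta$, with radii increasing in $J$, form an element of this poset. Given a finite subposet, choose them so small that $b_J$ lies properly in every box with cluster $J$ occurring there.

Now deform the subposet. First delete from each nest the members whose cluster is not in $\bar\Theta$. Then, for each $J\in\bar\Theta$ in order of increasing size, adjoin $b_J$ and delete the other members with cluster $J$. Each operation is order preserving, stays in the poset, and is related to the previous stage by inclusions. The final map is constant. So every finite subposet contracts in the poset. ∎

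Write $\operatorname{cd}X\le n$ if the cohomology of $X$ vanishes above degree $n$ for all local coefficients.

**Lemma 7.3.** $\operatorname{cd}U_\Theta\le jk-|\Theta|$.

*Proof.* For $J\in\Theta\cup\{\{1,\dots,j\}\}$, call the maximal proper subsets of $J$ in $\bar\Theta$ its *parts*. Choose two elements of $J$ in different parts, and let $\rho_J(x)$ be the distance between the corresponding points in the sup norm. Each $J\in\Theta$ is a part of a unique set $J^+$. Consider the semialgebraic map
$$\rho=(\rho_J/\rho_{J^+})_{J\in\Theta}:U_\Theta\to(0,\infty)^\Theta.$$
Since $\dim U_\Theta\le jk$, its fibers over a dense set of points $\eta$ have dimension at most $jk-|\Theta|$.

A semialgebraic set has a compact deformation retract and is homotopy equivalent to a complex of no greater dimension [BCR]. So it suffices to deform any compact $C\subset U_\Theta$ into $\rho^{-1}(\eta)$, for every sufficiently small $\eta$.

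If $h_J(x)=\prod[a_v,b_v]$, put $\mu_v=a_v/(a_v+1-b_v)$. Then $\mu_v\in[a_v,b_v]$, with $\mu_v=0$ if $a_v=0$ and $\mu_v=1$ if $b_v=1$. To *shrink $J$ by $\lambda\in(0,1]$* is to replace $x_i$ by $\mu+\lambda(x_i-\mu)$ for all $i\in J$. This keeps each point in its open face of the cube. It does not enlarge $h_{J'}$ for $J'\supset J$, and it applies a single homothety to the $h_{J'}$ with $J'\subset J$. So it preserves $U_\Theta$, and it is homotopic to the identity.

Choose $\delta\in(0,1]$ so that, on $C$, the sets $h_J(x)$ of two parts of the same set are always at distance at least $\delta$. Let all $\eta_J<\delta/2$. Treat the sets $J^+$ in order of increasing size. To treat $J^+$, shrink each of its parts $J\in\Theta$ by
$$\lambda_J=\eta_J\,u/\rho_J(x),$$
where $x$ is the current configuration, and $u\in[\delta,1]$ is to equal the value of $\rho_{J^+}$ after the shrinking.

Such a $u$ exists. Until a set is itself shrunk, its parts stay inside their original sets $h_J$. Thus $\rho_J(x)\ge\delta$, so $\lambda_J<1$, and the new value of $\rho_{J^+}$ lies in $[\delta,1]$. As a function of $u$, that value has Lipschitz constant at most $2\max_J\eta_J/\delta<1$. So there is a unique fixed point, and it depends continuously on $x$.

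After this step $\rho_J=\eta_J\rho_{J^+}$. Later steps move the points of $J^+$ only by a common homothety, so they preserve this equation. ∎

**Proposition 7.4.** *We have $W_j\simeq F(K,j)/\Sigma_j$, and $H^i(W_j,W_j')=0$ for $i>jk$ with all local coefficients. If $(j-1)(d-k-2)\ge k-1$ and $d\geq k+3$, then every formal embedding of order $j-1$ extends to order $j$, up to homotopy.*

*Proof.* Labeling gives a principal $\Sigma_j$-covering of $W_j$ with total space $|\mathcal W_\emptyset|\simeq F(K,j)$. This proves the first assertion and shows that $\operatorname{cd}W_j\le jk$.

The part of the covering over $W_j'$ is the union of the subcomplexes $|\mathcal W_{\{J\}}|$. The nonempty intersections of $p+1$ of them are the $|\mathcal W_\Theta|$ with $|\Theta|=p+1$. By Lemmas 7.2 and 7.3 and the Mayer–Vietoris spectral sequence, the union has $\operatorname{cd}\le jk-1$.

This union is equivariantly weakly equivalent to the finite-dimensional free $\Sigma_j$-space $\operatorname{hocolim}_{\Theta\ne\emptyset}U_\Theta$, so $\operatorname{cd}W_j'$ is finite. By A.5, $\operatorname{cd}W_j'\le jk-1$. The exact sequence of the pair gives the second assertion.

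By Lemma 7.1, the obstructions to extension lie in groups $H^i(W_j,W_j')$ with $i\ge(j-1)(d-2)+2$. These vanish if $(j-1)(d-2)+1\ge jk$, which is the stated inequality. ∎

**Remark 7.5.** The space $\operatorname{FE}_1$ is contractible by Lemma 2.1, and $W_2'$ is empty. For a labeled nest of width two, consider ball systems together with a point in each leaf ball. This space maps naturally, by equivalences, to both $\operatorname{Conf}(\Lambda)$ and $F(\mathbb R^d,2)$. So $\operatorname{FE}_2(K,\mathbb R^d)$ is weakly equivalent to the space of equivariant maps $F(K,2)\to S^{d-1}$.

## 8. The Main Proof

*Proof of Theorems A and B.* An embedding gives formal embeddings of all orders, by Proposition 2.2.

Suppose that $K$ has a formal embedding of order $m$, with $m(d-k-2)\ge k-1$. Proposition 7.4 applies for every $j>m$, so $K$ has formal embeddings of all orders.

Formal embeddings of all orders give a complement diagram, by Proposition 5.1. A complement diagram gives a dissection, by Proposition 6.2, and hence an embedding, by Lemma 6.1. This closes the circle of implications. ∎

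*Proof of Corollary C.* Here $d-k-2=\ell-1$, and $3(\ell-1)\ge2\ell-1$, so Theorem A applies with $m=3$. By Remark 7.5, $\phi$ determines a formal embedding of order two.

For $j=3$, the fiber in Lemma 7.1 is the homotopy fiber of $S^{d-1}\vee S^{d-1}\to S^{d-1}\times S^{d-1}$. Its first nonzero homotopy group is $\pi_{2d-3}=\mathbb Z$. Let $o(\phi)$ be the primary obstruction, which has degree $2d-2=3k$. By Proposition 7.4 there are no further obstructions. ∎

## Appendix A: Cubes and Coverings

A map is $n$-connected if its homotopy fibers are $(n-1)$-connected. A cube is $n$-cartesian if the map from its initial space to the homotopy limit of the others is $n$-connected. The term $n$-cocartesian is defined dually.

**A.1** ([G, §2]). An $r$-cube whose square faces are homotopy pushouts, and whose initial edges are $\kappa$-connected, is $(1+r(\kappa-1))$-cartesian.

**A.2** ([G, §2]). Let $X$ be a cube indexed by the subsets of an $r$-element set $T$. For each nonempty $U\subset T$, suppose that the face from $T-U$ to $T$ is $\kappa_U$-cartesian, with $\kappa_U$ nondecreasing in $U$. Then $X$ is $(r-1+\min\sum_\alpha\kappa_{U_\alpha})$-cocartesian, the minimum being taken over all partitions $\{U_\alpha\}$ of $T$.

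**A.3.** The $j$-cube of configuration spaces of $\mathbb R^d$ and forgetful maps is $((j-1)(d-2)+1)$-cartesian. To see this, take fibers in one direction. The result is the $(j-1)$-cube of complements of subsets of a set of $j-1$ points, and A.1 applies with $\kappa=d-1$.

**A.4** ([L, Theorem A.3.1]). Let $O$ be a functor from a small category to the open subsets of a space $X$. Suppose that for each $x\in X$, the full subcategory of those $i$ with $x\in O(i)$ is weakly contractible. Then $\operatorname{hocolim}O\to X$ is a weak equivalence.

**A.5.** If $p:\tilde X\to X$ is a finite surjective covering and $\operatorname{cd}X=n<\infty$, then $\operatorname{cd}\tilde X\ge n$. Indeed, for any local system $\mathcal G$, the surjection $p_*p^*\mathcal G\to\mathcal G$ induces a surjection $H^n(\tilde X;p^*\mathcal G)\to H^n(X;\mathcal G)$.

## Appendix B: Poincaré Embeddings of Discs

Let $Y^+=Y\cup_{S^{c-1}}D^c$. Suppose that a manifold $X$ contains, in codimension zero, the total space $U$ of a block bundle with fiber $D^c$. Write $\dot U$ for the associated sphere block bundle. A map $X\to Y^+$ is *split along $U$* if it is glued from a map $\overline{X-U}\to Y$ and a map $(U,\dot U)\to(D^c,S^{c-1})$ that sends each block of $\dot U$ to $S^{c-1}$ by a homotopy equivalence.

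We use the following case of the Browder–Casson–Haefliger–Sullivan–Wall theorem.

**Theorem B.1** ([Wa, Theorem 11.3 and its relative form]). *Let $E$ be a compact simply connected PL manifold of dimension $n\ge5$, and let $q\le n-3$. Every Poincaré embedding of $D^q$ in $E$ extending a locally flat PL embedding $S^{q-1}\subset\partial E$ is induced, relative to $\partial E$, by a proper locally flat PL embedding.*

**Lemma B.2.** *Let $E$ be a compact PL manifold of dimension $n=q+c$, where $c\ge3$ and $q\ge0$. Let $U\subset\partial E$ be a block bundle with fiber $D^c$ over a $(q-1)$-sphere $\Sigma$. Let $Y$ be simply connected, and let $g:E\to Y^+$ be a weak equivalence whose restriction to $\partial E$ is split along $U$. If $q=0$, assume also that $H_n(E,\partial E)\to H_n(Y^+,Y)$ is an isomorphism.*

*Then $\Sigma$ bounds a proper locally flat $q$-disc $\Delta\subset E$, having a regular neighborhood $\beta$ with $\beta\cap\partial E=U$. Moreover $g$ is homotopic, relative to $\partial E$, to a map that is split along $\beta$, compatibly with the splitting on $\partial E$, and for which $\overline{E-\beta}\to Y$ is a weak equivalence.*

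*Proof.* Suppose $q\ge2$, so that $n\ge5$. The map $\dot U\to\Sigma\times S^{c-1}$ is a homotopy equivalence. So the square formed by $\dot U$, $U$, $S^{c-1}$ and $D^c$ is equivalent to the triad
$$(D^q\times D^c;\ S^{q-1}\times D^c,\ D^q\times S^{c-1}).$$
The given data express $(E,\partial E)$, up to equivalence, as the union of this triad with $Y$.

The map $S^{c-1}\to D^c$ is $2$-connected and $U\to D^c$ is $0$-connected. Under these conditions the complementary piece $Y$ automatically satisfies Poincaré duality [GK1, Appendix C]. We therefore have a Poincaré embedding, and the conclusion is the statement that it is induced by a PL embedding. Theorem B.1 applies.

Suppose $q\le1$. After a homotopy in a collar, we may assume that $g$ maps each block of $U$ homeomorphically to $D^c$. Make $g$ transverse to the center of $D^c$. The preimage is a finite set of points with signed count $\pm1$ if $q=0$, and an arc together with finitely many circles if $q=1$.

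Choose an arc in the complement of the preimage joining two points of opposite sign, or joining a circle to the arc. Since $Y$ is simply connected, we may deform $g$ so that the image of the joining arc runs out along a radius of $D^c$ and returns along the same radius. The usual handle exchange along this arc then cancels the two points, or joins the circle to the arc by a band.

Repeating, we make the preimage a single $q$-disc $\Delta$. Radial expansion makes $g$ split along a neighborhood $\beta$. The space $\overline{E-\beta}$ is simply connected by general position. Its map to $Y$ is a homology isomorphism by excision and the five lemma, and hence a weak equivalence. ∎
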